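# π(x) − li(x) changes sign in every interval [X, CX]

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 1936 Ingham proved that $\pi(x)-\operatorname{li}(x)$ changes sign in every interval $[X,CX]$, assuming that the supremum of the real parts of the zeros of $\zeta$ is attained. We remove this assumption. The same conclusion holds for Chebyshev's race modulo 4. The main tool is a nonnegative, compactly supported weight that removes from the explicit formula all zeros to the right of a given line, except one conjugate pair. We also prove two of Ramaré's conjectured strong forms of Landau's equivalence theorem, with the exponent $1/4$ improved to $1/2-\varepsilon$, and show that $\sum_{n\le x}\mu(n)$ changes sign in $[X,X(\log\log X)^{1+\varepsilon}]$ for all large $X$.

## 1. Introduction

Nontrivial zeros are written $\rho=\beta+i\gamma$, and $\Theta$ is the supremum of the real parts of the zeros of $\zeta$. We write $\log_k$ for the $k$-fold iterated logarithm and RH for the Riemann Hypothesis.

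### 1.1. The primes

Littlewood [9] proved that $\pi(x)-\operatorname{li}(x)$ changes sign infinitely often. Ingham [4] proved that there is a sign change in every interval $[X,CX]$, *provided that $\zeta$ has a zero on the line $\Re s=\Theta$*; see also [11, Chapter 15]. Under RH, Montgomery and Vorhauer [12] obtained $C=19$ for $\psi(x)-x$.

The best unconditional localisation for $\pi(x)-\operatorname{li}(x)$ that I know of is due to Pintz [14], following work of Knapowski and Turán. It uses intervals $[X,X\exp(O(\sqrt{\log X}\log_2X))]$. Kaczorowski [6] proved that there are $\gg\log X$ sign changes up to $X$, and the best constant in the corresponding bound for $\psi(x)-x$ is in [3]. These counts do not bound the ratio of consecutive sign changes. The recently announced bound $\Theta\le 7/8$ [13] does not show that $\Theta$ is attained, and we do not use it.

**Theorem 1.** *There is an absolute constant $C_0$ such that each of*
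$$\pi(x)-\operatorname{li}(x),\qquad \psi(x)-x,\qquad \vartheta(x)-x$$
*changes sign in $[X,C_0X]$ for every $X\ge2$.*

*More precisely, for every $K>0$ there is $C>1$ such that each of the two sets*
$$\Big\{x\in[X,CX]:\ \pm\big(\pi(x)-\operatorname{li}(x)\big)>K\frac{\sqrt x}{\log x}\Big\}$$
*has measure $X^{1-o(1)}$ as $X\to\infty$. The same holds for $\psi(x)-x$ and $\vartheta(x)-x$, with threshold $K\sqrt x$.*

In the case that Ingham left open, where $\Theta$ is not attained, every $C>1$ is admissible (Proposition 7). In general $C$ depends on the hypothetical zeros off the critical line, so the proof gives no numerical value for $C_0$.

Theorem 1 extends to prime number races. Fix $q\ge1$ and a nonzero function $f:(\mathbb Z/q\mathbb Z)^\times\to\mathbb R$, extended by zero. Write $f=\sum_{\chi \bmod q}a_\chi\chi$, and put
$$\Delta_f(x)=\sum_{p\le x}f(p)-a_{\chi_0}\operatorname{li}(x),\qquad b_f=\frac1{\varphi(q)}\sum_{a\bmod q}f(a^2).$$
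As in the work of Knapowski and Turán [8], we need Haselgrove's condition:

$(\mathrm H_q)$ No $L(s,\chi)$ with $\chi$ modulo $q$ vanishes on the real segment $(0,1)$.

This is elementary for $q=1,3,4$, and Platt [16] verified it for $q\le400\,000$.

**Theorem 2.** *Assume $(\mathrm H_q)$. If $f(1)\ne0$, then for every $K>0$ there is $C>1$ such that each of the two sets*
$$\{x\in[X,CX]:\ \pm\Delta_f(x)>K\sqrt x/\log x\}$$
*has measure $X^{1-o(1)}$. If instead $b_f=0$, the same holds for some $K>0$.*

So, unconditionally for $q\le400\,000$, the difference $\pi(x;q,a)-\pi(x;q,a')$ for two distinct reduced classes changes sign in $[X,C_qX]$ for every $X\ge2$, provided that $a=1$, or that $a,a'$ are both squares or both nonsquares. This includes Chebyshev's race modulo 4. For races, $X^{1-o(1)}$ cannot be replaced by $\gg X$ without excluding the hypothetical configurations of zeros in [2].

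### 1.2. Möbius sums

Put
$$M(x)=\sum_{n\le x}\mu(n),\qquad m(x)=\sum_{n\le x}\frac{\mu(n)}n,\qquad \check m(x)=\sum_{n\le x}\frac{\mu(n)}n\log\frac xn,$$
$$r(x)=\sum_{n\le x}\frac{\Lambda(n)}n-\log x+\gamma_E,$$
where $\gamma_E$ is Euler's constant. The "identity factory" of Ramaré and Zuniga-Alterman [19], which prompted this paper, converts estimates for one such sum into estimates for another by integrating over the whole range $[1,x]$.

Ramaré [17] conjectured that such conversions can be made locally. Two of his strong forms of Landau's equivalence theorem assert that, for some constant $C$,
$$m(x)\ll\sup_{x/C<y\le Cx}\frac{|M(y)|}y+x^{-1/4},\qquad r(x)\ll\sup_{x/C<y\le Cx}\frac{|\psi(y)-y|}y+x^{-1/4}.$$
In [18] he obtained bounds of this type with remainder $x^{-c/\log_2x}$. The bound $\Theta\le7/8$ gives the remainder $x^{-1/8+\varepsilon}$. We obtain unconditionally the exponent that RH would give.

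**Theorem 3.** *For all $\delta,\varepsilon>0$ and $x\ge1$,*
$$|m(x)|+|\check m(x)-1|\ll_{\delta,\varepsilon}\sup_{x\le y\le(1+\delta)x}\frac{|M(y)|}{y}+x^{-1/2+\varepsilon},$$
$$|r(x)|\ll_{\delta,\varepsilon}\sup_{x\le y\le(1+\delta)x}\frac{|\psi(y)-y|}{y}+x^{-1/2+\varepsilon}.$$

We do not treat Ramaré's companion conjecture, which bounds $M$ in terms of $\psi$.

For sign changes of $M$, the best localisation I know of is again due to Pintz [15], with intervals of ratio $\exp(3(\log_2X)^{3/2})$.

**Theorem 4.** *Let $A(x)$ be one of*
$$M(x),\qquad xm(x),\qquad x(\check m(x)-1),\qquad\psi(x)-x,\qquad xr(x).\tag{1}$$
*There are constants $c,C>0$ such that, for all large $X$, the function $A(x)/\sqrt x$ takes a value above $c$ and a value below $-c$ in each of the following intervals:*

* *(a) $[X,X\log X]$, where $c$ and the lower bound for $X$ are effective;*
* *(b) $[X,CX\log_2X\log_3X]$;*
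* *(c) $[X,CX]$, if RH is false.*

Parts (a) and (b) are unconditional. For $M$ we do not reach a bounded ratio when RH is true.

### 1.3. The method

The starting point is an identity with positive coefficients:
$$e^{\rho u}+e^{-\pi\beta/\gamma}e^{\rho(u+\pi/\gamma)}=0.$$
Thus a positive average over a length $\pi/\gamma$ in $u=\log x$ removes the zero $\rho$ exactly. By zero-density estimates, $\sum1/|\gamma|$ converges over the zeros with $\beta>\sigma>1/2$. We can therefore remove all these zeros but one pair within a bounded length. The remaining pair produces the oscillation.

The terms $\operatorname{li}(x^\rho)$ that occur for $\pi(x)$ are not exponentials in $u$. An asymptotic expansion does not suffice, because the zeros being removed may lie to the right of the pair we keep. Lemma 6 overcomes this with an exact identity that preserves positivity.

Infinite convolutions of two-point measures are classical [5]. Section 4.3 adapts the argument of Littlewood and Ingham. The device of isolating a zero with $\zeta(s)/(s-\rho)$, used in Section 5.3, comes from Pintz's work [15].

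## 2. Notation and standard facts

For a function $w$ on $\mathbb R$, put $\widetilde w(s)=\int e^{sv}w(v)\,dv$, and similarly for a measure. If $w\in C_c^\infty$, then $\widetilde w$ decays faster than any power of $|\Im s|$ in vertical strips. Implied constants may depend on $q$, $f$ and any fixed weights.

We use the following facts, for a fixed character $\chi$ of conductor $q_\chi$.

**(F1)** [11, Chapter 14] The number of nontrivial zeros of $L(s,\chi)$ with $0<\gamma\le T$ is
$$\frac T{2\pi}\log\frac{q_\chi T}{2\pi e}+O(\log(T+2)).$$

**(F2)** [10, Theorem 12.1] For each $\sigma>1/2$ there is $\kappa>0$ such that $L(s,\chi)$ has $O(T^{1-\kappa})$ zeros with $\beta\ge\sigma$ and $|\gamma|\le T$, for $T\ge2$. Hence $\sum_{\beta\ge\sigma}1/|\rho|<\infty$, counting multiplicities.

**(F3)** [11, Chapter 12] For $x,T\ge2$,
$$\sum_{n\le x}\Lambda(n)\chi(n)=1_{\chi=\chi_0}x-\sum_{|\gamma|\le T}\frac{x^\rho}\rho+O\Big(\log x+\frac xT\log^2(xT)\Big).$$
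For primitive $\chi$ and nonintegral $x>1$, the left side equals $-\lim_{T\to\infty}\sum_{|\gamma|\le T}x^\rho/\rho$ plus a function continuous on $(1,\infty)$.

**(F4)** [20, Theorem 9.6(B)] For $-1\le\Re s\le2$ and $\tau=\Im s$ with $|\tau|\ge2$,
$$\log|\zeta(s)|=\sum_{|\gamma-\tau|\le1}\log|s-\rho|+O(\log|\tau|).$$

## 3. Two lemmas on positive weights

**Lemma 5.** *Let $\beta_j+i\gamma_j$ be a finite (possibly empty) or infinite sequence, with repetitions allowed, such that $\gamma_j>0$ and $\ell=\pi\sum_j1/\gamma_j<\infty$. There is a probability measure $\nu$ on $[0,\ell]$ with*
$$\widetilde\nu(s)=\prod_j\frac{1+e^{\pi(s-\beta_j)/\gamma_j}}{1+e^{-\pi\beta_j/\gamma_j}}.$$
*This function is entire and bounded in vertical strips. Its zeros, with multiplicity, are exactly the points $\beta_j+in\gamma_j$ with $n$ an odd integer.*

*Proof.* Let $Y_j$ be independent random variables taking the values $0$ and $\pi/\gamma_j$ with probabilities in the ratio $1:e^{-\pi\beta_j/\gamma_j}$. Let $\nu$ be the law of $\sum_jY_j$, which lies in $[0,\ell]$. Then $\widetilde\nu$ is entire and bounded in vertical strips, and bounded convergence gives the product formula.

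The $j$-th factor is $\mathbb E\,e^{sY_j}=1+O(1/\gamma_j)$, locally uniformly in $s$. So the product converges absolutely, and its zeros are those of its factors. ∎

Call a function *unimodal* if it is nondecreasing up to some point and nonincreasing after it.

**Lemma 6.** *Let $w\in C_c^\infty(\mathbb R)$ be a unimodal probability density supported in $[0,L]$, and put*
$$h(t)=\int_0^\infty\frac{e^{-zt}}{\widetilde w(z)}\,dz\qquad(t>0).$$
*Let $P$ be right-continuous and locally of bounded variation on $(0,\infty)$, and put*
$$S(t)=\int w(u-t)\,u\,dP(u).$$
*Then $h(t)=1/t+O(1/t^2)$. Moreover, for all large $U$ there is a function $w_U$ on $[0,L]$ such that*
$$w_U(y)=\big(1+O(1/U)\big)w(y)\quad\text{uniformly in }y,\tag{2}$$
$$\int_0^Lw_U(y)P(U+y)\,dy=\int_2^Uh(t)S(t)\,dt+\kappa_0,\tag{3}$$
*where $\kappa_0$ does not depend on $U$. In particular $w_U\ge0$ for large $U$.*

*Proof.* For $z\ge0$ we have $1\le\widetilde w(z)\le e^{Lz}$. Hence
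$$\frac1{t+L}\le h(t)\le\frac1t,\qquad\frac1{(t+L)^2}\le-h'(t)\le\frac1{t^2}.\tag{4}$$
By Tonelli's theorem,
$$\int_0^Lw(v)\,u\,h(u-v)\,dv=u\int_0^\infty e^{-zu}\,dz=1\qquad(u>L).\tag{5}$$

For $U>L+2$ define
$$g_U(u)=u\int_2^Uh(t)w(u-t)\,dt.$$
This is a smooth function supported in $[2,U+L]$. It does not depend on $U$ when $u\le L+2$, and by (5) it equals $1$ on $[L+2,U]$. Fubini's theorem and integration by parts give
$$\int_2^Uh(t)S(t)\,dt=\int g_U\,dP=-\int g_U'(u)P(u)\,du.$$
This is (3), with $w_U(y)=-g_U'(U+y)$ and $\kappa_0=\int_2^{L+2}g_U'(u)P(u)\,du$.

It remains to prove (2). For $u=U+y$ with $0\le y\le L$, we have $g_U(u)=\int_y^Lw(v)\,u\,h(u-v)\,dv$. Therefore
$$w_U(y)=w(y)\,u\,h(U)-\int_y^Lw(v)D(u,v)\,dv,$$
where $D(u,v)=h(u-v)+uh'(u-v)$. By (4), $uh(U)=1+O(1/U)$ and $D(u,v)=O(U^{-2})$.

Differentiating (5) shows that $\int_0^Lw(v)D(u,v)\,dv=0$. Hence
$$\int_y^Lw(v)D(u,v)\,dv\ll U^{-2}\min\Big(\int_0^yw,\ \int_y^Lw\Big)\le U^{-2}L\,w(y),$$
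where the last step uses unimodality. This proves (2). ∎

## 4. Proof of Theorems 1 and 2

### 4.1. Setup

Assume $(\mathrm H_q)$. For $0<\Re\rho<1$ put
$$c(\rho)=\sum_\chi a_\chi\operatorname{ord}_{s=\rho}L(s,\chi),\qquad Z=\{\rho:c(\rho)\ne0\}.$$
Sums over $Z$ run over distinct points. The set $Z$ has no real points. Since $f$ is real, $a_{\bar\chi}=\overline{a_\chi}$ and $c(\bar\rho)=\overline{c(\rho)}$. The functional equation gives $c(1-\bar\rho)=c(\rho)$.

The set $Z$ is nonempty. To see this, let $\chi^*$ be the primitive character inducing $\chi$. If $Z$ were empty, (F3) would show that $\sum_\chi a_\chi\sum_{n\le x}\Lambda(n)\chi^*(n)$ has no jumps. But it jumps by $f(p)\log p$ at each prime $p\nmid q$, and some of these jumps are nonzero by Dirichlet's theorem. It follows that
$$\Theta_f:=\sup_{\rho\in Z}\beta\ge\tfrac12.$$

Define
$$R(x)=\sum_{n\le x}\Lambda(n)f(n)-a_{\chi_0}x,\qquad P(u)=\sum_{2\le n\le e^u}\frac{\Lambda(n)f(n)}{\log n}-a_{\chi_0}\operatorname{li}(e^u).$$
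Then $u\,dP(u)=dR(e^u)$. The prime number theorem for progressions, applied to the squares of primes, gives
$$P(\log x)=\Delta_f(x)+(b_f+o(1))\frac{\sqrt x}{\log x}.\tag{6}$$
From (F3) with $T=x$, and partial summation,
$$|R(x)|+|\Delta_f(x)|\ll x^{\Theta_f}\log^2x.\tag{7}$$
Finally, let $w\in C_c^\infty$ be supported in $[-1,\infty)$. Integrating (F3) against $w$ and letting $T\to\infty$ gives
$$\int w(v)R(e^{t+v})\,dv=-\sum_{\rho\in Z}\frac{c(\rho)}\rho\,\widetilde w(\rho)e^{\rho t}+O(t)\qquad(t\ge2).\tag{8}$$
The series converges absolutely.

### 4.2. The case $\Theta_f>1/2$

**Proposition 7.** *Suppose that $\Theta_f>1/2$ and*
$$\log C>2\pi\sum_{\rho\in Z,\ \beta=\Theta_f,\ \gamma>0}\frac1\gamma.$$
*For every $\varepsilon>0$ and all large $X$, each of the inequalities $\pm\Delta_f(x)>x^{\Theta_f-\varepsilon}$ holds on a subset of $[X,CX]$ of measure at least $X^{1-\varepsilon}$. The same is true with $R$ in place of $\Delta_f$.*

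The sum converges by (F2), and it is empty if $\Theta_f$ is not attained.

*Proof.* **Step 1: the weight.** For $\sigma>1/2$ let
$$\ell(\sigma)=\pi\sum_{\rho\in Z,\ \beta>\sigma,\ \gamma>0}\frac1\gamma.$$
By (F2) and dominated convergence, we can fix $\sigma$ with
$$\max(\tfrac12,\Theta_f-\varepsilon)<\sigma<\Theta_f,\qquad 2\ell(\sigma)<\log C.$$
Choose a line $\Re s=\beta_0>\sigma$ that meets $Z$. Let $\rho_0=\beta_0+i\gamma_0$ be the point of $Z$ on this line with least positive ordinate.

Apply Lemma 5 to all points of $Z$ with $\beta>\sigma$ and $\gamma>0$, except $\rho_0$. We obtain a measure $\nu$ on $[0,\ell]$, where $\ell=\ell(\sigma)-\pi/\gamma_0$. Its transform vanishes at these points and at their conjugates. By the minimality of $\gamma_0$, it does not vanish at $\rho_0$.

Fix $\eta>0$ with $\eta\gamma_0<\pi/2$ and $2\ell(\sigma)+2\eta<\log C$. Let $\phi$ be a smooth probability density supported in $[0,\eta]$. Then $\Re\widetilde\phi(\rho_0)>0$. Put
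$$\lambda=\ell+\eta,\qquad L=2\lambda,\qquad w=\nu*\phi*\big(\lambda^{-1}1_{[0,\lambda]}\big).$$
The function $w$ is a smooth probability density supported in $[0,L]$, and
$$L+2\pi/\gamma_0<\log C.\tag{9}$$

We have $w(v)=\lambda^{-1}\int_{v-\lambda}^v\nu*\phi$, and $\nu*\phi$ is supported in $[0,\lambda]$. So $w$ is nondecreasing for $v\le\lambda$ and nonincreasing for $v\ge\lambda$. The transform of $1_{[0,\lambda]}$ vanishes only on the imaginary axis, so $\widetilde w(\rho_0)\ne0$.

**Step 2: the oscillation.** With $S$ as in Lemma 6,
$$S(t)=\int w(u-t)\,dR(e^u)=-\int w'(v)R(e^{t+v})\,dv.$$
The transform of $-w'$ is $s\widetilde w(s)$. The only points of $Z$ with $\beta>\sigma$ that survive in (8) are $\rho_0$ and $\bar\rho_0$. Thus
$$S(t)=-2\Re\big(c(\rho_0)\widetilde w(\rho_0)e^{\rho_0t}\big)+O(e^{\sigma t}).$$
Since $h(t)=1/t+O(1/t^2)$, we have
$$\int_2^Uh(t)e^{\rho_0t}\,dt=\big(1+O(1/U)\big)\frac{e^{\rho_0U}}{\rho_0U}.$$
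Now Lemma 6, together with (6) and $\beta_0>\sigma>1/2$, gives
$$\int_0^Lw_U(y)\Delta_f(e^{U+y})\,dy=\frac{e^{\beta_0U}}U\big(\alpha\cos(\gamma_0U+\theta)+o(1)\big)\tag{10}$$
for some constants $\alpha>0$ and $\theta\in\mathbb R$. Here $0\le w_U\ll1$.

**Step 3: the measure.** Fix a sign. Choose $U\in[\log X,\log X+2\pi/\gamma_0]$ so that the cosine in (10) equals $\pm1$. By (9), all the points $x=e^{U+y}$ with $0\le y\le L$ lie in $[X,CX]$. The integral of $\pm w_U\Delta_f$ in (10) is then $\gg X^{\beta_0}/\log X$.

The points where $\pm\Delta_f(x)\le x^{\Theta_f-\varepsilon}$ contribute at most $O(X^{\Theta_f-\varepsilon})$, which is $o(X^{\beta_0}/\log X)$. By (7), the remaining values of $y$ have measure $\gg X^{\beta_0-\Theta_f}(\log X)^{-3}$. Since $\beta_0>\Theta_f-\varepsilon$, the corresponding values of $x$ have measure at least $X^{1-\varepsilon}$ for large $X$.

For $R$, formula (8) directly gives the analogue of (10), with $w$ in place of $w_U$ and without the factor $1/U$. Step 3 applies unchanged. ∎

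Since $C$ does not depend on $\varepsilon$, this proves Theorem 2 when $\Theta_f>1/2$.

### 4.3. The case $\Theta_f=1/2$

By symmetry, all of $Z$ now lies on the critical line. Integrating (F3) gives $\int_2^uR(e^t)\,dt\ll e^{u/2}$. Two integrations by parts then give
$$P(u)=\frac{R(e^u)}u+\int_2^u\frac{R(e^t)}{t^2}\,dt+O(1)=\frac{R(e^u)}u+O\Big(\frac{e^{u/2}}{u^2}\Big).$$
By (6),
$$E(u):=ue^{-u/2}\Delta_f(e^u)=e^{-u/2}R(e^u)-b_f+o(1).\tag{11}$$

Fix a smooth even probability density $k$ supported in $[-1,1]$, and put $\hat k(y)=\widetilde k(iy)$. For fixed $0<\eta<1$, apply (8) with $w(v)=\eta^{-1}k(v/\eta)e^{-v/2}$. As $t\to\infty$,
$$\int k(v)E(t+\eta v)\,dv=J_\eta(t)-b_f+o(1),\qquad J_\eta(t)=-\sum_{\rho\in Z}\frac{c(\rho)}\rho\hat k(\eta\gamma)e^{i\gamma t}.\tag{12}$$
The function $J_\eta$ is real and uniformly almost periodic.

It suffices to find $\eta$ with
$$\sup_{\mathbb R}J_\eta>b_f+K,\qquad\inf_{\mathbb R}J_\eta<b_f-K.\tag{13}$$
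Indeed, almost periodicity then provides $\delta,L_0>0$ such that every interval of length $L_0$ contains points $t_\pm$ with $\pm(J_\eta(t_\pm)-b_f)>K+2\delta$. For large $t_\pm$, the average of $\pm E$ in (12) exceeds $K+\delta$. By (7), $E(u)\ll u^3$. So $\pm E>K$ on a subset of $[t_\pm-1,t_\pm+1]$ of measure $\gg t_\pm^{-3}$. This gives the theorem with $C=e^{L_0+2}$.

**Suppose $b_f=0$.** Since $Z$ is nonempty, $J_\eta$ is not identically zero for small $\eta$. It has mean zero, because $Z$ has no real points. A nonzero real almost periodic function of mean zero takes both signs, so (13) holds for some $K>0$.

**Suppose $f(1)\ne0$.** In this paragraph the implied constants do not depend on $\eta$. Since $\sum_\chi a_\chi=f(1)$, (F1) gives
$$N(T):=\sum_{0<\gamma\le T}c(\rho)=\frac{f(1)}{2\pi}T\log T+d_fT+O(\log(T+2)).$$
The constant $d_f$ is real, because $\chi$ and $\bar\chi$ have the same conductor. Thus $\Im N(T)\ll\log(T+2)$. Using $1/\rho=1/(i\gamma)+O(\gamma^{-2})$, we get
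$$J_\eta(\pm\eta)=-2\sum_{\gamma>0}\frac{\hat k(\eta\gamma)}\gamma\Big(\pm\Re c(\rho)\sin(\eta\gamma)+\Im c(\rho)\cos(\eta\gamma)\Big)+O(1).$$

The derivative of $\hat k(\eta T)\cos(\eta T)/T$ is $O(T^{-2})$, and $N$ vanishes near $0$. By partial summation, the cosine terms contribute $O(1)$.

For the sine terms put $g(y)=\hat k(y)\sin(y)/y$. This is a Schwartz function, and $\int_0^\infty g=\frac\pi2\int_{-1}^1k=\frac\pi2$. We also have
$$\eta\,\Re N(y/\eta)=\frac{f(1)}{2\pi}\,y\log\frac1\eta+O(1+y^2).$$
Therefore
$$\sum_{\gamma>0}\Re c(\rho)\,\eta\, g(\eta\gamma)=-\int_0^\infty\eta\,\Re N(y/\eta)\,g'(y)\,dy=\frac{f(1)}4\log\frac1\eta+O(1).$$
Hence $J_\eta(\pm\eta)=\mp\frac12f(1)\log(1/\eta)+O(1)$. For any $K$, (13) holds once $\eta$ is small enough. This completes the proof of Theorem 2. ∎

### 4.4. Deduction of Theorem 1

Take $q=1$ and $f=1$. The measure statement for $\pi(x)-\operatorname{li}(x)$ is Theorem 2. The statement for $R(x)=\psi(x)-x$ follows from Proposition 7 if $\Theta>1/2$, and from (11) otherwise. The statement for $\vartheta$ follows because $\psi(x)-\vartheta(x)\ll\sqrt x$ and $K$ is arbitrary.

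So all three functions change sign in $[X,CX]$ for $X\ge X_0$, say, with $X_0\ge2$. Then $C_0=CX_0$ works for every $X\ge2$. ∎

## 5. Proof of Theorems 3 and 4

### 5.1. Preliminaries

Extend the functions (1) by zero for $x<1$. Each satisfies $A(x)\ll x$. Their Mellin transforms $F(s)=\int_1^\infty A(x)x^{-s-1}dx$ are, in order,
$$\frac1{s\zeta(s)},\qquad\frac1{(s-1)\zeta(s)},\qquad\frac1{(s-1)^2\zeta(s)}-\frac1{s-1},$$
$$-\frac{\zeta'(s)}{s\zeta(s)}-\frac1{s-1},\qquad\frac1{s-1}\Big(-\frac{\zeta'(s)}{\zeta(s)}-\frac1{s-1}+\gamma_E\Big).$$
In each case $F$ is regular at $s=1$ and has a pole at every nontrivial zero of $\zeta$. The function
$$G(s)=(s-1)\zeta(s)F(s)$$
is holomorphic and of polynomial growth in $1/4\le\Re s\le2$. Mellin inversion gives
$$\int w(v)A(e^{t+v})\,dv=\frac1{2\pi i}\int_{(2)}F(s)\widetilde w(s)e^{st}\,ds\tag{14}$$
whenever $w$ is smooth and, with all its derivatives, decays faster than any exponential.

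The next lemma lets us move the contour without any lower bound for $|\zeta'(\rho)|$.

**Lemma 8.** *Let $1/2\le\sigma<1$. Let $B$ be entire and bounded in vertical strips, and suppose that $B/\zeta$ has only finitely many poles in $\Re s>\sigma$. There are constants $\tau_0,C_1$ such that*
$$|B(s)/\zeta(s)|\le|\tau|^{C_1\log(1/\delta)},\qquad\tau=\Im s,$$
*whenever $0<\delta\le1/2$, $\sigma+\delta\le\Re s\le2$ and $|\tau|\ge\tau_0$.*

*Proof.* By (F4),
$$|\zeta(s)|\ge|\tau|^{-O(1)}\prod_{|\gamma-\tau|\le1}|s-\rho|.$$
The product has $O(\log|\tau|)$ factors, and those with $\beta\le\sigma$ are at least $\delta$.

Let $D(z)$ be the product of $z-\rho$ over the other zeros with $|\gamma-\tau|\le1$. For large $|\tau|$, the function $B/D$ is entire. Each of these zeros has $|s-\rho|<2$, so $|D(z)|\ge1$ on the circle $|z-s|=3$. The maximum principle gives $B(s)/D(s)\ll1$, and the lemma follows. ∎

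### 5.2. Proofs of Theorem 3 and Theorem 4(c)

*Proof of Theorem 3.* We may assume $\varepsilon<1/2$. Put $\sigma=1/2+\varepsilon/2$ and $L=\log(1+\delta)$. Count zeros of $\zeta$ with multiplicity. By (F2), we can choose $H>0$ with
$$\pi\sum_{\beta>\sigma,\ \gamma>H}\frac1\gamma\le\frac L2.$$
Let $\nu$ be the measure that Lemma 5 associates with these zeros. Let $\phi$ be a smooth probability density supported in $[0,L/2]$, and put
$$Q(s)=\prod_{\beta>\sigma,\ |\gamma|\le H}(s-\rho),\qquad w=Q\Big(-\frac d{dv}\Big)(\nu*\phi).$$
Then $w$ is supported in $[0,L]$, and $\widetilde w=Q\,\widetilde\nu\,\widetilde\phi$ does not vanish at $1$. Rescale $w$ so that $\widetilde w(1)=1$.

The function $F\widetilde w$ is holomorphic in $\Re s>\sigma$. By Lemma 8 with $B=\widetilde\nu$, and the decay of $\widetilde\phi$, it decays rapidly in $1/2+\varepsilon\le\Re s\le2$. Moving the contour in (14) gives
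$$\int_0^Lw(v)A(xe^v)\,dv\ll x^{1/2+\varepsilon}.$$

Take $A(x)=xg(x)$, where $g$ is $m$, $\check m-1$ or $r$. Since $\int w(v)e^v\,dv=1$, we obtain the local identity
$$g(x)=\int_0^Lw(v)e^v\big(g(x)-g(xe^v)\big)\,dv+O(x^{-1/2+\varepsilon}).\tag{15}$$
For $x\le y\le(1+\delta)x$, partial summation gives
$$m(y)-m(x)=\frac{M(y)}y-\frac{M(x)}x+\int_x^y\frac{M(z)}{z^2}\,dz.$$
The same formula holds with $r$ in place of $m$ and $\psi(z)-z$ in place of $M(z)$. Inserting these into (15) proves the bounds for $m(x)$ and $r(x)$.

The last display also extends the bound for $m(x)$ to $m(y)$ throughout $[x,(1+\delta)x]$. Since $\check m(y)-\check m(x)=\int_x^ym(z)\,dz/z$, the bound for $\check m(x)-1$ follows from (15). ∎

*Proof of Theorem 4(c).* Fix $\sigma\in(1/2,\Theta)$. Choose a zero $\rho_0=\beta_0+i\gamma_0$ with $\beta_0>\sigma$ that has least positive ordinate on its vertical line. Apply Lemma 5 to the zeros $\rho\ne\rho_0$ with $\beta>\sigma$ and $\gamma>0$, repeated according to multiplicity. Put $w=\nu*\phi$, where $\phi$ is a smooth probability density supported in $[0,1/\gamma_0]$.

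Then $w\ge0$ has compact support, and $\widetilde w(\rho_0)\ne0$. The poles of $F\widetilde w$ in $\Re s>\sigma$ are exactly $\rho_0$ and $\bar\rho_0$. Let $j+1$ be their order. By Lemma 8, we may move the contour in (14) to a line strictly between $\sigma$ and $\beta_0$. This gives
$$\int w(v)A(e^{t+v})\,dv=t^je^{\beta_0t}\big(\alpha\cos(\gamma_0t+\theta)+o(1)\big)$$
with $\alpha>0$. Choose $t\in[\log X,\log X+2\pi/\gamma_0]$ so that the cosine is $\pm1$. Then $\pm A(x)\gg X^{\beta_0}$ for some $x\in[X,CX]$. Since $\beta_0>1/2$, this proves (c). ∎

### 5.3. Proof of Theorem 4(a) and (b)

Here we remove all the zeros at once, using Riemann's kernel [20, §10.1]:
$$\xi(s)=\tfrac12s(s-1)\pi^{-s/2}\Gamma(s/2)\zeta(s)=\widetilde\Phi(s-\tfrac12),$$
$$\Phi(v)=\sum_{n\ge1}\big(4\pi^2n^4e^{9v/2}-6\pi n^2e^{5v/2}\big)e^{-\pi n^2e^{2v}}.$$
The function $\Phi$ is even and positive, and $\Phi(v)\asymp\exp(9|v|/2-\pi e^{2|v|})$. In particular,
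$$\int_{|v|>V}\Phi(v)e^{|v|/2}\,dv\ll\exp(-3e^{2V})\qquad(V\ge0).\tag{16}$$

Let $\rho_1=\frac12+i\gamma_1$, with $\gamma_1=14.13\ldots$, be the first zero of $\zeta$. It is simple. Since $\xi(\rho_1)=0$, we may define
$$\Phi_1(v)=\int_v^\infty\Phi(y)e^{i\gamma_1(y-v)}\,dy=-\int_{-\infty}^v\Phi(y)e^{i\gamma_1(y-v)}\,dy.$$
The first formula for $v\ge0$ and the second for $v\le0$ show that $|\Phi_1|\ll\Phi$. Fubini's theorem gives $\widetilde\Phi_1(s-\frac12)=\xi(s)/(s-\rho_1)$.

Let $\phi$ be the density of a sum of independent uniform variables on the intervals $[0,1/(20j^2)]$, $j\ge1$. It is supported in $[0,1/10]$. Since $\gamma_1/10<\pi/2$, we have $\widetilde\phi(i\gamma_1)\ne0$. The $j$-th factor of $\widetilde\phi(z)$ has modulus at most $e^{|\Re z|/(20j^2)}\min(1,40j^2/|z|)$. Hence, in vertical strips,
$$\widetilde\phi(z)\ll\exp\big(-c_1\sqrt{|z|}\big)\tag{17}$$
for some $c_1>0$. In particular $\phi$ is smooth. Define
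$$I(u)=\int\phi(v)\,e^{-(u+v)/2}A(e^{u+v})\,dv.$$
Then $I(u)\ll e^{u/2}$ for all real $u$.

The function $F(s)\xi(s)=\frac12s\pi^{-s/2}\Gamma(s/2)G(s)$ is holomorphic and decays exponentially in $1/4\le\Re s\le2$. Apply (14) to the weights $e^{-v/2}(\Phi*\phi)(v)$ and $e^{-v/2}(\Phi_1*\phi)(v)$, and move the contour to $\Re s=1/4$. We get
$$\int\Phi(v)I(t+v)\,dv=O(e^{-t/4}),\qquad\int\Phi_1(v)I(t+v)\,dv=\alpha_1e^{i\gamma_1t}+O(e^{-t/4}),$$
where $\alpha_1=(F\xi)(\rho_1)\,\widetilde\phi(i\gamma_1)\ne0$.

The second estimate shows that $\int\Phi(v)|I(t+v)|\,dv\gg1$ for large $t$. Combining this with the first, we find that for both signs
$$\int\Phi(v)\max\big(\pm I(t+v),0\big)\,dv\gg1.\tag{18}$$

Now let $V=V(X)\ge0$ and $t=\log X+V$, and suppose that
$$\int_{|v|>V}\Phi(v)|I(t+v)|\,dv\to0\qquad(X\to\infty).\tag{19}$$
By (18), there is an absolute $c>0$ such that, for large $X$, both $I>c$ and $I<-c$ occur in $[t-V,t+V]$. Since $\phi$ is a probability density on $[0,1/10]$, the function $A(x)/\sqrt x$ then takes values above $c$ and below $-c$ in
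$$[X,\ e^{2V+1/10}X].$$
It remains to choose $V$ so that (19) holds.

**(a)** Take $e^{2V}=\frac12\log X$. By (16), the integral in (19) is $\ll\exp(t/2-\frac32\log X)$, which tends to zero. Also $e^{2V+1/10}<\log X$. All the constants used are effective.

**(b)** By part (c), we may assume RH. Lemma 8 with $B=1$, $\sigma=1/2$ and $\delta=1/u$ shows that, for large $u$,
$$F\big(\tfrac12+\tfrac1u+i\tau\big)\ll(|\tau|+2)^{O(\log u)}.$$
This bound also holds for $|\tau|\le\tau_0$, where the left side is $\ll u^{O(1)}$. Apply (14) to the weight $e^{-v/2}\phi(v)$, move the contour to $\Re s=1/2+1/u$, and use (17). For large $u$,
$$|I(u)|\le\int_{\mathbb R}(|\tau|+2)^{O(\log u)}e^{-c_1\sqrt{|\tau|}}\,d\tau\le\exp(C_2\log u\log_2u).$$

Take $e^{2V}=C_2\log_2X\log_3X$. For $V<|v|\le\log t$ and large $X$, we have $|I(t+v)|\le\exp(2e^{2V})$. By (16), this range contributes $O(\exp(-e^{2V}))$ to (19). By (16) and the bound $I(u)\ll e^{u/2}$, the range $|v|>\log t$ contributes $O(\exp(t/2-3t^2))$. Both tend to zero, so (19) holds. ∎
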